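\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\la{\lambda}
\def\Ga{\Gamma}
\def\io{\iota}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\K{\mathbb{K}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\title[Matrix-valued weights of arbitrary rank]
{Reflection and determinism for matrix-valued weights of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Matrix-valued orthogonal polynomials have a singular weight wherever the
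recurrence operator does not have maximal spectral multiplicity. A sharp
inequality is proved for weights of any rank: the transmission angles of every
right limit of the recurrence add up to at least $\pi/2$ times the rank of the
weight. For invertible weights this is Remling's theorem. It is deduced that
stationary recurrences are reflectionless in all their open channels, that a
stationary potential which is non-deterministic at every site leaves no
absolutely continuous spectrum of any multiplicity, and that Rakhmanov's theorem
holds on a strip. An example shows that right limits need not have any
reflectionless channel.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A self-adjoint $(2N+1)$-term recurrence is solved by $N\times N$-matrix-valued
orthogonal polynomials, see Dur\'an and Van Assche \cite{DuraVA} and the survey
\cite{DamaPS}. Groenevelt, Ismail and Koelink \cite{GroeIK} express the weight of
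these polynomials, for $N=2$, through the spectral decomposition of the
operator. Their formula shows that the weight is a singular matrix on the simple
spectrum, and one of their two examples has a weight of rank one throughout.
This is common. Already for a $5$-term recurrence with constant coefficients, or
for the Laplacian on a strip, the rank is in general maximal on only a part of
the spectrum. When no explicit spectral decomposition is available, one would
like to know what a weight of a given rank says about the recurrence.

For $N=1$ there is a well-developed answer. Remling \cite{Reml}, building on
Breimesser and Pearson \cite{BreiP}, proved that all right limits of a Jacobi
matrix are reflectionless on the set where the weight is positive. This unifies
several earlier results: the semicontinuity theorem of Last and Simon
\cite{LastS}, the Denisov-Rakhmanov theorem \cite{Deni}, and Kotani's theorem
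\cite{Kota}, \cite{Simo} that an ergodic potential with absolutely continuous
spectrum is determined by its past.

For $N>1$ the reflectionless property and its consequences have been obtained
for invertible weights, see \cite{KotaS}, \cite[\S 6]{DamaKS}, \cite{CarvF}.
Less is known for the other ranks. Kotani and Simon \cite{KotaS} showed that on a
strip the multiplicity counts the vanishing Lyapunov exponents, but they obtain
reflectionlessness and determinism when all exponents vanish. What remains true
if only some vanish is called the Kotani-Simon problem by Ge, Jitomirskaya and
You \cite{GeJY}, who give a partial solution under a partial hyperbolicity
assumption with a two-dimensional centre. Solution criteria for the individual
multiplicities are given in \cite{OlivC}. Positivity of the smallest exponent is
known for independent potentials, by Goldsheid and Margulis \cite{GoldM}, and for
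related models accessible to the theory of random matrix products.

In this paper we treat all ranks at once. To each bond of the recurrence we
attach $N$ transmission angles in $[0,\pi/2]$, the value $\pi/2$ meaning that a
channel has no reflection. Theorem \ref{thm:main} states that for every right
limit these angles add up to at least $\pi/2$ times the rank of the weight. In
Section \ref{sec:stat} we apply this to stationary coefficients. Theorem
\ref{thm:refl} shows that the number of reflectionless channels is then exactly
the rank of the weight, with no hyperbolicity assumption. Theorem
\ref{thm:nondet} shows that there is no absolutely continuous spectrum at all if
no value of the potential is determined by the preceding ones. On a strip this
gives positivity of \emph{all} Lyapunov exponents for almost every energy,
without any independence, mixing or Markov property. In Section \ref{sec:rakh} we
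bound the integral of the rank, and we obtain a Rakhmanov theorem from the case
of equality. The example of Section \ref{sec:example} shows that Theorem
\ref{thm:main} is sharp for every $N$, and that the literal analogue of Remling's
theorem is false for singular weights. To our knowledge Theorems \ref{thm:main},
\ref{thm:refl}, \ref{thm:nondet} and \ref{thm:rakh} are new for weights that are
not invertible.

The proof does not use value distribution theory. It measures the angles through
which the Cayley transform of the operator moves a finite-dimensional subspace.
The idea of bounding spectral multiplicity by commutators goes back to Putnam and
Kato \cite{Kato}, and Proposition \ref{prop:unitary} is a version, for
projections and with angles in place of the trace norm, of an inequality of
Voiculescu \cite{Voic}. Lemma \ref{lem:speed} is related to the triangle
inequalities for principal angles in \cite{QiuZL}.

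\section{Transmission angles from matrix-valued weights}\label{sec:angles}

In this section we define the transmission angles and prove the basic
inequality. We consider operators
\begin{equation}\label{eq:J}
(Ju)_n \,=\, A_nu_{n+1}+B_nu_n+A_{n-1}^\ast u_{n-1}
\end{equation}
on $\ell^2(\N;\C^N)$, with $\N=\{0,1,\dots\}$ and $u_{-1}=0$, or on
$\ell^2(\Z;\C^N)$. We call these one-sided and two-sided, and we use the
following assumptions;
\begin{enumerate}[(a)]
\item the $N\times N$-matrices $A_n$, $B_n$ are uniformly bounded and
$B_n=B_n^\ast$;
\item every $A_n$ is invertible.
\end{enumerate}
A bounded $5$-term operator with entries $a_n>0$, $b_n$, $c_n$, as in
\cite[\S 2]{GroeIK}, is the case
\begin{equation}\label{eq:5term}
A_n=\begin{pmatrix} a_{2n}&0\\ b_{2n+1}&a_{2n+1}\end{pmatrix},\qquad
B_n=\begin{pmatrix} c_{2n}&b_{2n}\\ \overline{b_{2n}}&c_{2n+1}\end{pmatrix}.
\end{equation}

Let $\io_n$ be the inclusion of $\C^N$ at the site $n$. For a one-sided $J$
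satisfying (a), (b), the polynomials generated by
$\la P_n=A_nP_{n+1}+B_nP_n+A_{n-1}^\ast P_{n-1}$, $P_{-1}=0$, $P_0=I$, are
orthonormal for the spectral measure of $J$ compressed to the site $0$, see
\cite{DamaPS}. Let $W(\la)\,d\la$ be the absolutely continuous part of this
measure. Since the range of $\io_0$ is cyclic,
\[
m(\la)\,=\,\rank W(\la)
\]
is the multiplicity function of the absolutely continuous part of $J$. A
\emph{right limit} of $J$ is a two-sided operator $J'$ with
$A'_n=\lim_j A_{n+n_j}$, $B'_n=\lim_j B_{n+n_j}$ for some sequence
$n_j\to\infty$. It satisfies (a), but not necessarily (b).

The next definitions only need (a), and apply to one-sided and two-sided
operators. Let $z=x+iy$, $y>0$, and $R=(J-z)^{-1}$. Fix $n$, let $Q=Q_n$ be the
projection onto the sites $\le n$, and put $Q^\perp=1-Q$. Let $R_-$, $R_+$ be the
resolvents of the compressions of $J$ to $\ran Q$, $\ran Q^\perp$, and put
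\[
M_-=\io_n^\ast R_-\io_n,\qquad M_+=\io_{n+1}^\ast R_+\io_{n+1},\qquad
\Ga_\pm=-\im (M_\pm^{-1})\ge 0.
\]
Taking Schur complements, the block of $R$ at the sites $n$, $n+1$ is
\begin{equation}\label{eq:G}
G=\begin{pmatrix}G_{--}&G_{-+}\\ G_{+-}&G_{++}\end{pmatrix}
=\begin{pmatrix}M_-^{-1}&A_n\\ A_n^\ast&M_+^{-1}\end{pmatrix}^{-1},\qquad
G_{--}^{-1}=M_-^{-1}-A_nM_+A_n^\ast .
\end{equation}
The functions $M_\pm$, $-M_\pm^{-1}$, $G$ are matrix-valued Herglotz functions,
so they have finite boundary values at almost every $\la\in\R$. We write
$M_\pm(\la)$, etc., for these, and all identities persist on the boundary.

With $\Ga=\diag(\Ga_-,\Ga_+)$ we have $\im G=G^\ast\Ga G$, which says that
$s=I+2i\Ga^{1/2}G\Ga^{1/2}$ is unitary. Its lower left block is $i t_n$, where
\[
t_n\,=\,2\,\Ga_+^{1/2}\,G_{+-}\,\Ga_-^{1/2}
\]
is the transmission matrix familiar from quantum transport \cite{CaroCNS}. So the
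singular values of $t_n$ are $\sin\theta_1,\dots,\sin\theta_N$ with
$\theta_j\in[0,\pi/2]$. We call the $\theta_j$ the \emph{transmission angles},
and we put
\[
\Theta_n\,=\,\theta_1+\dots+\theta_N\,=\,\tr\arcsin|t_n|.
\]
Finally, $d\omega_z(\la)=\pi^{-1}y\,|\la-z|^{-2}d\la$ is the harmonic measure,
and quantities belonging to a right limit carry a prime.

\begin{thm}\label{thm:main}
Let $J$ be one-sided and satisfy {\rm (a), (b)}. For every $z$ in the upper
half-plane
\begin{equation}\label{eq:main}
\liminf_{n\to\infty}\Theta_n(z)\,\ge\,\frac{\pi}{2}\int_\R m\,d\omega_z .
\end{equation}
For every right limit $J'$ and every $n\in\Z$ the same lower bound holds for
$\Theta'_n(z)$, and
\begin{equation}\label{eq:mainbdry}
\Theta'_n(\la)\,\ge\,\frac{\pi}{2}\,\rank W(\la)\qquad
\text{for almost every }\la\in\R.
\end{equation}
\end{thm}

To compare this with the usual notion, put
\[
D_n(\la)\,=\,\bigl(M_-(\la)^\ast\bigr)^{-1}-A_nM_+(\la)A_n^\ast .
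\]
A two-sided operator is called reflectionless on a set if $D_n(\la)=0$ almost
everywhere on that set.

\begin{lemma}\label{lem:kernel}
For almost every $\la$, the number of transmission angles equal to $\pi/2$ is
$\dim\ker D_n(\la)$.
\end{lemma}

\begin{proof}
As $s$ is unitary, this number is the dimension of the kernel of
$s_{--}=I+2i\Ga_-^{1/2}G_{--}\Ga_-^{1/2}$. By \eqref{eq:G} we have
$G_{--}^{-1}=D_n-2i\Ga_-$. If $s_{--}\xi=0$ and $u=G_{--}\Ga_-^{1/2}\xi$, then
$\xi=-2i\Ga_-^{1/2}u$, so $(D_n-2i\Ga_-)u=-2i\Ga_-u$ and $D_nu=0$. Conversely, if
$D_nu=0$ and $\xi=-2i\Ga_-^{1/2}u$, then $G_{--}\Ga_-^{1/2}\xi=u$ and
$s_{--}\xi=0$. So the two kernels are isomorphic.
\end{proof}

Since no angle exceeds $\pi/2$, Theorem \ref{thm:main} and Lemma
\ref{lem:kernel} give the following.

\begin{cor}\label{cor:rank}
For almost every $\la$ we have $\rank t'_n(\la)\ge m(\la)$, and equality implies
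$\dim\ker D'_n(\la)=m(\la)$.
\end{cor}

Where $W$ is invertible, equality is automatic and $D'_n=0$. This is Remling's
theorem. The proof of Theorem \ref{thm:main} starts by giving the angles a
geometric meaning.

\begin{lemma}\label{lem:cayley}
Let $U=(J-\bar z)(J-z)^{-1}=1+2iyR$. Then $Q^\perp UQ$ and $t_n(z)$ have the same
non-zero singular values.
\end{lemma}

\begin{proof}
For $f\in\ran Q$ we have $Q^\perp Rf=-R_+\io_{n+1}A_n^\ast(Rf)_n$. This vector
lies in the range of $R_+\io_{n+1}$, so it is determined by its value at $n+1$.
That is, $Q^\perp RQ=X_+\io_{n+1}^\ast RQ$ with $X_+=R_+\io_{n+1}M_+^{-1}$. The
same argument for $R^\ast$, with the two halves interchanged, gives
$Q^\perp RQ=Q^\perp R\io_nX_-$ with $X_-=M_-^{-1}\io_n^\ast R_-$. Hence
$Q^\perp UQ=2iy\,X_+G_{+-}X_-$. From
$yR_\pm^\ast R_\pm=yR_\pm R_\pm^\ast=\im R_\pm$ we get $yX_+^\ast X_+=\Ga_+$ and
$yX_-X_-^\ast=\Ga_-$. Now use the polar decompositions of $X_\pm$.
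\end{proof}

Call a real polynomial $g$ \emph{admissible} if $g(0)=0$ and
$4u(1-u)g'(u)^2\le1$ on $[0,1]$. The polynomials
\begin{equation}\label{eq:gp}
g_p(u)=\int_0^u\sum_{j=0}^p\binom{2j}{j}4^{-j}(2w-1)^{2j}\,dw
\end{equation}
are admissible and increase to $\arcsin\sqrt u$ on $[0,1]$, since the full series
sums to $(4w(1-w))^{-1/2}$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the
trace norm and the Hilbert-Schmidt norm.

\begin{lemma}\label{lem:speed}
Let $Q$ be an orthogonal projection and $0\le\Pi\le1$. Let $U_\tau$,
$0\le\tau\le1$, be unitary with $\frac{d}{d\tau}U_\tau=iU_\tau K_\tau$, where
$K_\tau=K_\tau^\ast$ is trace class and continuous in trace norm. Put
$C_\tau=QU_\tau^\ast\Pi U_\tau Q$ and assume that $C_0$ has finite rank. Then for
admissible $g$
\[
|\tr g(C_1)-\tr g(C_0)|\,\le\,\int_0^1\|Q^\perp K_\tau Q\|_1\,d\tau .
\]
\end{lemma}

\begin{proof}
Put $\Pi_\tau=U_\tau^\ast\Pi U_\tau$. Then $C=C_\tau$ is differentiable in trace
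norm, with derivative
\[
iQ[\Pi_\tau,K_\tau]Q=i[C,QK_\tau Q]+iQ\Pi_\tau Q^\perp K_\tau Q
-iQK_\tau Q^\perp\Pi_\tau Q .
\]
The commutator has trace zero after multiplication by $g'(C)$. So
\[
\frac{d}{d\tau}\tr g(C)=-2\im\tr(ZQ^\perp K_\tau Q),\qquad
Z=g'(C)\,Q\Pi_\tau Q^\perp .
\]
Since $\Pi_\tau^2\le\Pi_\tau$, we have
$ZZ^\ast=g'(C)(Q\Pi_\tau^2Q-C^2)g'(C)\le g'(C)^2(C-C^2)\le\frac14$. Hence the
derivative is at most $\|Q^\perp K_\tau Q\|_1$ in absolute value.
\end{proof}

\begin{prop}\label{prop:unitary}
Let $U$ be a unitary operator on a separable Hilbert space, and let $m_U$ be the
multiplicity function of its absolutely continuous part. Let $Q_n$ be orthogonal
projections of finite rank converging strongly to $1$. Then
\[
\liminf_{n\to\infty}\ \tr\arcsin|Q_n^\perp UQ_n|\,\ge\,
\frac{\pi}{2}\int_\T m_U\,d\sigma ,
\]
where $\sigma$ is the normalized Lebesgue measure on the unit circle $\T$.
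\end{prop}

\begin{proof}
Fix $r\ge1$, and let $\chi$ be the $r\times r$ diagonal matrix function on $\T$
whose $j$-th entry is the indicator function of $\{m_U\ge j\}$. Then $U$ has a
reducing subspace on which it is multiplication by the variable in
$\chi L^2(\T;\C^r)$. Let $H_j$ be the projection of $L^2(\T;\C^r)$ onto the
Fourier modes $\ge j$. Define $\Pi_j=\chi H_j\chi$ on the reducing subspace and
$\Pi_j=0$ on its complement. Then $0\le\Pi_j\le1$, $\Pi_0=U^\ast\Pi_1U$, and
$\Pi_0-\Pi_1$ has finite rank.

We need the following form of Szeg\H{o}'s limit theorem. For a bounded matrix
function $\phi$ and $p\ge1$,
\begin{equation}\label{eq:szego}
\tr\bigl((H_0\phi)^p-(H_1\phi)^p\bigr)=\int_\T\tr\phi^p\,d\sigma .
\end{equation}
If $\phi$ is a trigonometric polynomial, the left hand side is the finite sum of
\[
\tr\bigl(\hat\phi(n_1-n_2)\,\hat\phi(n_2-n_3)\cdots\hat\phi(n_p-n_1)\bigr)
\]
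over $(n_1,\dots,n_p)\in\Z^p$ with $\min_in_i=0$. The summand is invariant under
a common shift of the $n_i$. So the condition can be replaced by $n_1=0$, which
gives the right hand side. The operator in \eqref{eq:szego} is a sum of $p$
products, each containing the finite rank factor $H_0-H_1$. Therefore its trace
is continuous under bounded strong convergence of $\phi$, and Fej\'er means give
the general case.

Take $\phi=\chi=\chi^2$. Then \eqref{eq:szego} gives
$\tr(\Pi_0^p-\Pi_1^p)=\int\min(m_U,r)\,d\sigma$ for every $p\ge1$. Since
$\Pi_0-\Pi_1$ has finite rank and $Q_n\to1$ strongly, the same continuity
argument shows for admissible $g$ that
\begin{equation}\label{eq:limit}
\lim_{n\to\infty}\bigl(\tr g(Q_n\Pi_0Q_n)-\tr g(Q_n\Pi_1Q_n)\bigr)
=g(1)\int_\T\min(m_U,r)\,d\sigma .
\end{equation}

Now fix $Q=Q_n$ and put $\tilde Q=UQU^\ast$, so that
$\tr g(Q\Pi_0Q)=\tr g(\tilde Q\Pi_1\tilde Q)$. By the singular value
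decomposition there are orthonormal bases $e_j$ of $\ran Q$ and $\tilde e_j$ of
$\ran\tilde Q$ with $\langle e_j,\tilde e_k\rangle=\delta_{jk}\cos\theta_j$,
$\theta_j\in[0,\pi/2]$. Then $\tilde e_j=\cos\theta_j\,e_j+\sin\theta_j\,w_j$,
where the $w_j$ with $\theta_j>0$ are orthonormal in $\ran Q^\perp$, and the
$\sin\theta_j$ are the singular values of $Q^\perp UQ$. Put
$iK=\sum_j\theta_j(w_je_j^\ast-e_jw_j^\ast)$. Then $\tilde Q=e^{iK}Qe^{-iK}$ and
$\|Q^\perp KQ\|_1=\sum_j\theta_j$. Lemma \ref{lem:speed} with $\Pi=\Pi_1$ and
$U_\tau=e^{i\tau K}$ yields
\[
|\tr g(Q\Pi_0Q)-\tr g(Q\Pi_1Q)|\,\le\,\sum_j\theta_j
\,=\,\tr\arcsin|Q^\perp UQ|.
\]
Combine this with \eqref{eq:limit} for $g=g_p$, and let $p,r\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $\la\mapsto(\la-\bar z)/(\la-z)$ carries $\omega_z$ to $\sigma$. So
\eqref{eq:main} follows from Lemma \ref{lem:cayley} and Proposition
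\ref{prop:unitary}. For a right limit, strong resolvent convergence shows that
$M_\pm(z)$ at the bond $(n+n_j,n+n_j+1)$ converges to $M'_\pm(z)$ at the bond
$(n,n+1)$. Hence $\Theta'_n(z)=\lim_j\Theta_{n+n_j}(z)$ obeys the same bound.
Take $z=\la+iy$ and let $y\downarrow0$. For almost every $\la$ we have
$\Theta'_n(z)\to\Theta'_n(\la)$ and, by Fatou's theorem,
$\int m\,d\omega_z\to m(\la)$. This gives \eqref{eq:mainbdry}.
\end{proof}

\section{Stationary recurrences}\label{sec:stat}

In this section $J$ is two-sided and satisfies (a), (b). In Section
\ref{ssec:refl} we determine the number of reflectionless channels for recurrent
coefficients, and in Section \ref{ssec:nondet} we use the result to exclude
absolutely continuous spectrum for random potentials.

Put $m_\pm(\la)=\rank\im M_\pm(\la)=\rank\Ga_\pm(\la)$. These are the ranks of
the weights of the two halves of $J$. They do not depend on the bond, up to null
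sets. Indeed, if $\tilde M_+$ belongs to the next bond, then
$M_+^{-1}=B_{n+1}-z-A_{n+1}\tilde M_+A_{n+1}^\ast$, so
$\Ga_+(\la)=A_{n+1}\im\tilde M_+(\la)A_{n+1}^\ast$, and similarly for $\Ga_-$.
The absolutely continuous part of $J$ has multiplicity $\rank\im G=m_++m_-$.

\subsection{Reflectionless channels}\label{ssec:refl}

We call $J$ \emph{recurrent} if its coefficient sequence is a pointwise limit of
its own translates by $n_j$, both for some sequence $n_j\to+\infty$ and for some
sequence $n_j\to-\infty$. By Poincar\'e's recurrence theorem this holds almost
surely for every bounded stationary process. It holds for every element of a
minimal system, in particular for almost periodic coefficients.

\begin{thm}\label{thm:refl}
Let $J$ be recurrent. Then for every $n\in\Z$ and almost every $\la$
\[
\dim\ker\Bigl(\bigl(M_-(\la)^\ast\bigr)^{-1}-A_nM_+(\la)A_n^\ast\Bigr)
\,=\,m_+(\la)\,=\,m_-(\la),
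\]
and every transmission angle is $0$ or $\pi/2$.
\end{thm}

\begin{proof}
The operator $J$ is a right limit of its own right half, whose weight has rank
$m_+$. By Corollary \ref{cor:rank} and the definition of $t_n$,
\[
m_+\,\le\,\rank t_n\,\le\,\min(m_+,m_-).
\]
So $\rank t_n=m_+\le m_-$, and Corollary \ref{cor:rank} gives $\dim\ker D_n=m_+$.
By Lemma \ref{lem:kernel} all $m_+$ non-zero angles equal $\pi/2$. Reversing the
order of the sites gives $m_-\le m_+$.
\end{proof}

\begin{remark}\label{rmk:KS}
Consider an ergodic Schr\"odinger operator on a strip, so $A_n=I$ and $B_n$ is
real, with Lyapunov exponents $\gamma_1\ge\dots\ge\gamma_N\ge0$. Kotani and Simon
\cite{KotaS} proved that, almost surely and for almost every $\la$, the
multiplicity of the absolutely continuous spectrum is twice the number of
$j\le N$ with $\gamma_j(\la)=0$. So by Theorem \ref{thm:refl} the number of these
$j$ equals $\dim\ker D_n(\la)$.
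\end{remark}

\subsection{Example: case of a non-deterministic potential}\label{ssec:nondet}

We now write
\[
B_n=B_n^0+\diag(v_{nN},v_{nN+1},\dots,v_{nN+N-1}),\qquad v_i\in\R,
\]
and we call $(A_n,B_n^0)_{n\in\Z}$ the background and $(v_i)_{i\in\Z}$ the
potential. We assume that $(A_n,B^0_n,v_{nN},\dots,v_{nN+N-1})_{n\in\Z}$ is a
bounded stationary process satisfying (a), (b). The background may be constant.
The last assumption is
\begin{enumerate}
\item[(c)] for every $i$, the conditional law of $v_i$, given the background and
$(v_j)_{j<i}$, is almost surely not a point mass.
\end{enumerate}

\begin{thm}\label{thm:nondet}
Under these assumptions, almost surely neither $J$ nor its two halves have
absolutely continuous spectrum.
\end{thm}

For $N=1$ one uses that $M_-$ determines $M_+$. For a singular weight Theorem
\ref{thm:refl} only supplies the equation $\det D_n=0$. This equation is linear
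in the minors of $M_+$, and we show that the possible futures produce too many
independent vectors of minors to satisfy it.

Fix the background. For a bounded real sequence $v=(v_i)_{i\ge0}$, let $M(v)$ be
the function $M_+$ at the bond $(-1,0)$. Let $\K$ be the field of germs of
meromorphic functions at $z=\infty$. Let $p(v)\in\K^d$ be the vector of all
minors of $M(v)$ of orders $0,1,\dots,N$, starting with the empty minor $1$. Put
$p_\infty=(1,0,\dots,0)$, the vector of minors of the zero matrix. A polynomial
is called multi-affine if it has degree at most one in each variable.

\begin{lemma}\label{lem:affine}
Let $\ell$ be a $\K$-linear form on $\K^d$ with $\ell(p_\infty)\ne0$. There is a
non-zero multi-affine complex polynomial $f$ in finitely many of the $v_i$ such
that $\ell(p(v))=0$ implies $f(v)=0$.
\end{lemma}

\begin{proof}
Put $F(v)=\ell(p(v))$. We first check that $F$ is not identically zero. By
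Jacobi's formula for the minors of an inverse, the entries of
$\det(M(v)^{-1})\,p(v)$ are, up to sign, the minors of $M(v)^{-1}$. The matrix
$M(v)^{-1}-\diag(v_0,\dots,v_{N-1})$ does not depend on $v_0,\dots,v_{N-1}$. So
$\det(M(v)^{-1})F(v)$ is a polynomial in these variables, and the coefficient of
$v_0\cdots v_{N-1}$ is $\ell(p_\infty)\ne0$.

The Neumann series for the resolvent shows that every Laurent coefficient of
$F(v)$ at $\infty$ is a polynomial in finitely many $v_i$, and that the exponents
of $z$ are bounded above independently of $v$. Let $\nu$ be the largest exponent
whose coefficient is not identically zero, and let $f(v)$ be this coefficient. It
remains to show that $f$ is affine in each $v_i$.

Let $v^0$ be $v$ with $v_i$ replaced by $0$. By the rank one resolvent formula,
\[
M(v)=M(v^0)-\frac{v_i}{1+v_i\rho}\,Y,
\]
where $Y$ has rank at most one, $\rho=O(1/z)$ is a diagonal entry of the
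resolvent for $v^0$, and neither depends on $v_i$. Minors are affine along a rank
one direction, so $F(v)=F(v^0)+\beta v_i/(1+v_i\rho)$ with $\beta\in\K$
independent of $v_i$. Taking $v_i=1$ shows that $\beta=O(z^\nu)$. Hence
$f(v)=f(v^0)+\beta_\nu v_i$, where $\beta_\nu$ is the coefficient of $z^\nu$ in
$\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondet}]
Condition on the background and on $(v_i)_{i<0}$, and let $\kappa$ be the
conditional law of $v=(v_i)_{i\ge0}$. For almost every conditioning two things
hold. There is a set $\mathcal F$ with $\kappa(\mathcal F)=1$ on which $J$ is
recurrent. Moreover, under $\kappa$ the law of $v_i$ given $v_0,\dots,v_{i-1}$ is
almost surely not a point mass, for each $i\ge0$. Fix such a conditioning. Note
that $A=A_{-1}$, $M_-$ and $m_-$ are now fixed.

No non-zero multi-affine polynomial $f(v_0,\dots,v_i)$ vanishes $\kappa$-almost
surely. Indeed, write $f=f_0+v_if_1$ with $f_0,f_1$ depending on the earlier
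variables. If $f=0$ almost surely, then $f_1=0$ almost surely, since otherwise
$v_i$ would be determined with positive probability. Then also $f_0=0$ almost
surely, and induction on $i$ gives $f_0\equiv f_1\equiv0$.

By Lemma \ref{lem:affine}, every linear form that annihilates $p(v)$ for all
$v\in\mathcal F$ annihilates $p_\infty$. Hence
\begin{equation}\label{eq:span}
p_\infty=\sum_{j=1}^r c_j\,p(v^{(j)}),\qquad v^{(j)}\in\mathcal F,\quad c_j\in\K .
\end{equation}
We take the $p(v^{(j)})$ linearly independent. By Cramer's rule the $c_j$ are
then rational expressions in the entries of the $M(v^{(j)})$. These entries are
of bounded type in the upper half-plane, and the functions of bounded type form a
field. So the $c_j$ extend to the upper half-plane, they have finite boundary
values almost everywhere, and \eqref{eq:span} holds at almost every $\la\in\R$.

For almost every $\la$ the matrix $X=(M_-(\la)^\ast)^{-1}$ exists and is
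invertible. The expression $\det(X-AMA^\ast)$ is a linear form in the vector of
minors of $M$, and its value at $p_\infty$ is $\det X$. So \eqref{eq:span} gives
\[
0\ne\det X=\sum_{j=1}^rc_j(\la)\det\bigl(X-A\,M(v^{(j)})(\la)\,A^\ast\bigr).
\]
By Theorem \ref{thm:refl} every determinant on the right vanishes at almost every
$\la$ with $m_-(\la)>0$. Therefore $m_-=0$ almost everywhere. By Theorem
\ref{thm:refl} again, $m_+=0$ almost everywhere for all $v\in\mathcal F$.
\end{proof}

Combining Theorem \ref{thm:nondet} with the result recalled in Remark
\ref{rmk:KS} gives the following.

\begin{cor}
For a Schr\"odinger operator on a strip with a bounded ergodic potential
satisfying {\rm (c)}, the smallest Lyapunov exponent $\gamma_N(\la)$ is positive
for almost every $\la$.
\end{cor}

Theorem \ref{thm:nondet} also applies to \eqref{eq:5term} with constant $a_n$,
$b_n$ and with $c_i=v_i$, and to the analogous $(2N+1)$-term operators.
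Assumption (c) holds for instance for independent Bernoulli variables, and for
$v_i=\varphi(x_i)$ with $\varphi$ bounded and strictly increasing and $x$ any
non-deterministic stationary Gaussian sequence.

\begin{remark}
For $N>1$ it is not enough that the potential as a whole is non-deterministic. On
the strip of width $3$, put an arbitrary potential on the middle row and zero on
the outer rows. The sequences with values in $\C(1,0,-1)^t$ form a reducing
subspace on which $J$ is the free Jacobi operator.
\end{remark}

\section{The integral of the rank and Rakhmanov's theorem}\label{sec:rakh}

We return to one-sided operators satisfying (a), (b), and consider
\eqref{eq:main} for large $z$. For $N=1$ the inequality below is due to Deift and
Simon \cite{DeifS} in the ergodic case and to Poltoratski and Remling in general,
see \cite{ShamS} and references given there.

\begin{thm}\label{thm:rakh}
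We have
\begin{equation}\label{eq:DS}
\int_\R\rank W(\la)\,d\la\,\le\,4\liminf_{n\to\infty}\|A_n\|_1 .
\end{equation}
Assume that $A_n\to I$ and that equality holds. Then $B_{n+1}-B_n\to0$, the
ordered eigenvalues of $B_n$ converge to limits $\beta_1\le\dots\le\beta_N$, and
$\rank W(\la)=\#\{j:|\la-\beta_j|<2\}$ for almost every $\la$.
\end{thm}

There is no assumption on the essential spectrum, and $W$ need not be invertible
anywhere. For the $5$-term operator \eqref{eq:5term} we have
$\|A_n\|_1^2=(a_{2n}+a_{2n+1})^2+|b_{2n+1}|^2$. The example of
\cite[\S 4]{GroeIK} has $a_n\to\frac12$, $b_n\to0$ and rank two on $[-1,1]$, so
it gives equality in \eqref{eq:DS}.

\begin{proof}
For $z=iy$, $y\to\infty$, we have $\Ga_\pm=y+O(1)$ and
$G_{+-}=y^{-2}A_n^\ast+O(y^{-3})$ uniformly in $n$. So
$y\Theta_n(iy)=2\|A_n\|_1+O(1/y)$. The function
$h(z)=\frac{\pi}{2}\int m\,d\omega_z$ satisfies $yh(iy)\to\frac12\int m\,d\la$,
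and \eqref{eq:DS} follows from \eqref{eq:main}.

Now assume $A_n\to I$ and $\int m\,d\la=4N$. Let $J'$ be a right limit, so
$A'_n=I$. Put $Q=Q_0$, $Y=\io_0+\io_1$ and $J_\tau=J'-(1-\tau)YY^\ast$, with
resolvent $R_\tau$ and Cayley transform $U_\tau=1+2iyR_\tau$. Then $J_1=J'$, and
$J_0$ commutes with $Q$. Since $U_\tau^\ast R_\tau=R_\tau^\ast$, we have
\[
\frac{d}{d\tau}U_\tau=iU_\tau K_\tau,\qquad K_\tau=-2yX_\tau X_\tau^\ast,\qquad
X_\tau=R_\tau^\ast Y .
\]
Apply Lemma \ref{lem:speed} with $\Pi=Q^\perp$ and $g=g_p$, let $p\to\infty$, and
use Lemma \ref{lem:cayley}. Together with Theorem \ref{thm:main} this gives
\begin{equation}\label{eq:chain}
h(z)\le\Theta'_0(z)\le\int_0^1 2y\,\|Q^\perp X_\tau X_\tau^\ast Q\|_1\,d\tau
\le\int_0^1 y\,\|X_\tau\|_2^2\,d\tau=:\tilde h(z),
\end{equation}
where the last step is
$2\|Q^\perp XX^\ast Q\|_1\le\|Q^\perp X\|_2^2+\|QX\|_2^2$. As
$y\|X_\tau\|_2^2=\tr\im(Y^\ast R_\tau Y)$, the function $\tilde h$ is harmonic
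and $y\tilde h(iy)\to\tr Y^\ast Y=2N$. So $u=\tilde h-h$ is non-negative and
harmonic with $yu(iy)\to0$. Harnack's inequality gives $u(i)\le yu(iy)$ for
$y\ge1$, hence $u\equiv0$.

Thus equality holds throughout \eqref{eq:chain}. By continuity the last two
integrands agree for every $\tau$. At $\tau=0$ this says that
$Z_-=QX_0=R_0^\ast\io_0$ and $Z_+=Q^\perp X_0=R_0^\ast\io_1$ satisfy
\[
2\|Z_+Z_-^\ast\|_1=\|Z_+\|_2^2+\|Z_-\|_2^2 .
\]
Choose a contraction $O$ with $\|Z_+Z_-^\ast\|_1=\tr(OZ_+Z_-^\ast)$. Then
$\|OZ_+-Z_-\|_2^2=\|OZ_+\|_2^2-\|Z_+\|_2^2\le0$. So $Z_-=OZ_+$ and
$\|Z_-\|_2=\|Z_+\|_2$, which forces $Z_-^\ast Z_-=Z_+^\ast Z_+$. In other words,
$\im(\io_0^\ast R_0\io_0)=\im(\io_1^\ast R_0\io_1)$ for all $z$. The spectral
measures of $J_0$ at the sites $0$ and $1$ therefore coincide, and their first
moments give $B'_0=B'_1$.

Translates of right limits are right limits, so every right limit has constant
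coefficients $B'_n=B'$. By compactness $B_{n+1}-B_n\to0$. If $\beta_j$ are the
eigenvalues of $B'$, then $J'$ is a direct sum of shifted free Jacobi operators,
and Corollary \ref{cor:rank} gives
\[
m(\la)\le\rank\Ga'_+(\la)=\#\{j:|\la-\beta_j|<2\}.
\]
Both sides have integral $4N$, so they agree almost everywhere. This determines
the $\beta_j$ from $m$, by reading off the jumps from left to right. So all right
limits have the same $\beta_j$, and the eigenvalues of $B_n$ converge to them.
\end{proof}

\begin{cor}
Let $J=\Delta+V$ on the half-strip $\N\times\{1,\dots,N\}$, where $\Delta$ is the
adjacency operator and $V$ is a bounded real potential. If the absolutely
continuous parts of $J$ and $\Delta$ are unitarily equivalent, then $V(n,j)\to0$
as $n\to\infty$.
\end{cor}

\begin{proof}
Here $A_n=I$ and $B_n=B+\diag V(n,\cdot)$, where $B$ has zero diagonal. The
operator $\Delta$ gives equality in \eqref{eq:DS}, so by Theorem \ref{thm:rakh}
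the eigenvalues of $B_n$ converge to those of $B$. Hence
$\sum_jV(n,j)^2=\tr B_n^2-\tr B^2\to0$.
\end{proof}

\section{Example: a weight of rank one with a reflecting right limit}
\label{sec:example}

In view of Theorem \ref{thm:refl} one might expect every right limit to have at
least $\rank W$ reflectionless channels. We show that this fails, and that
\eqref{eq:mainbdry} cannot be improved. The operator is the free Jacobi operator,
folded into $N$ strands and written in a basis that rotates from strand to
strand.

Let $f_0,\dots,f_{2N-1}$ be an orthonormal basis of $\C^{2N}$. Let $S$
interchange $f_{2j}$ and $f_{2j+1}$ for $0\le j\le N-1$. Let $T$ interchange
$f_{2j-1}$ and $f_{2j}$ for $1\le j\le N-1$, and annihilate $f_0$ and $f_{2N-1}$.
Put $\theta=\pi/(2N)$, and for $0\le i\le N-1$ put
$\phi_i=\lceil i/2\rceil\theta$ and
\[
l_i=\cos\phi_i\,f_i+\sin\phi_i\,f_{2N-1-i},\qquad
r_i=-\sin\phi_i\,f_i+\cos\phi_i\,f_{2N-1-i}.
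\]
Let $\mathcal L$ be the span of the $l_i$, so the $r_i$ span $\mathcal L^\perp$.
Note that $l_0=f_0$ and $r_0=f_{2N-1}$.

The operator $T$ annihilates $l_0$ and interchanges $l_{2j-1}$ and $l_{2j}$. For
even $N$ it fixes the remaining vector $l_{N-1}$, because then
$\phi_{N-1}=\pi/4$. So $\mathcal L$ reduces $T$. For $S$ we find
\[
Sl_{2j}=\cos\theta\,l_{2j+1}-\sin\theta\,r_{2j+1},\qquad
Sl_{2j+1}=\cos\theta\,l_{2j}+\sin\theta\,r_{2j},\qquad 2j+1\le N-1,
\]
and $Sl_{N-1}=\cos\theta\,l_{N-1}+\sin\theta\,r_{N-1}$ for odd $N$. So the block
$S_{+-}$ of $S$ from $\mathcal L$ to $\mathcal L^\perp$ is $\sin\theta$ times a
unitary matrix.

For $L\ge2$ let $\Delta_L$ be the adjacency matrix of the path $e_1,\dots,e_L$,
and consider the cell
\[
1\otimes\Delta_L+S\otimes e_1e_1^\ast+T\otimes e_Le_L^\ast
\qquad\text{on }\ \C^{2N}\otimes\C^L .
\]
In the basis $f_i\otimes e_k$ this is the adjacency matrix of a single path from
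$l_0\otimes e_L$ to $r_0\otimes e_L$. It is also block tridiagonal for the
ordered sites
\[
\mathcal L\otimes e_L,\ \dots,\ \mathcal L\otimes e_1,\
\mathcal L^\perp\otimes e_1,\ \dots,\ \mathcal L^\perp\otimes e_L .
\]
Put the cells $L=2,3,\dots$ in a row, and join the last vertex of each path to
the first vertex of the next. The result has the form \eqref{eq:J} and is
unitarily equivalent to the free Jacobi operator on $\ell^2(\N)$. Between
consecutive cells $A_n=\diag(1,0,\dots,0)$. We replace this by
$\diag(1,2^{-L},\dots,2^{-L})$ and call the resulting operator $J$.

\begin{prop}
The operator $J$ satisfies {\rm (a), (b)}, and its weight has rank one almost
everywhere on $(-2,2)$. It has a right limit for which all $N$ transmission
angles at the bond $(0,1)$ equal $\pi/(2N)$ for every $\la\in(-2,2)$.
\end{prop}

\begin{proof}
The last modification is trace class, so the first statement follows from the
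Kato-Rosenblum theorem. The right limit along the centres of the cells has
$A'_n=I$ and $B'_n=0$, except that
\[
\begin{pmatrix}B'_0&A'_0\\ A_0'^\ast&B'_1\end{pmatrix}=S .
\]
For $\la=2\cos k$, $0<k<\pi$, the free Weyl function equals $-e^{-ik}$. So
\eqref{eq:G} gives $G^{-1}=S-e^{ik}$ and $\Ga_\pm=\sin k$. Since $S^2=1$, we get
$G=(S+e^{ik})/(1-e^{2ik})$. Hence $t'_0$ is a unimodular multiple of $S_{+-}$,
and all its singular values equal $\sin\theta$.
\end{proof}

So equality holds in \eqref{eq:mainbdry} on $(-2,2)$, while for $N\ge2$ no
channel is reflectionless. The conductance
$\tr|t'_0|^2=N\sin^2(\pi/(2N))$ even tends to zero with $N$, so it cannot replace
$\frac2\pi\Theta'_0$ in Theorem \ref{thm:main}. Direct sums with free Jacobi
operators give equality for every rank $1\le m\le N$. The matrices $A_n^{-1}$ are
not uniformly bounded in this example, and we do not settle here whether a
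reflectionless channel must exist when they are.

\end{document}
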